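# The Dirichlet problem and the Kato square root estimate under doubling and a Poincaré inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hofmann, Le and Morris solved the $L^p$ Dirichlet problem for real, non-symmetric, $t$-independent equations whose degeneracy is an $A_2$ weight. We remove the $A_2$ condition: doubling and a Poincaré inequality suffice. The boundary may be a metric measure space, an extra factor $t^\gamma$ with $|\gamma|<1$ is allowed, and solutions are unique. The main step is a proof of the Kato square root estimate, for complex coefficients, under doubling and a Poincaré inequality alone.

## 1. Introduction

### Previous results

Let $A(x)$ be a real, bounded, uniformly elliptic matrix, not necessarily symmetric, and consider $\operatorname{div}(w(x)A(x)\nabla u)=0$ in $\mathbb R^{n+1}_+$. For $w=1$, the $L^p$ Dirichlet problem is solvable for some $p<\infty$. This is due to Kenig, Koch, Pipher and Toro [KKoPT] for $n=1$, and to Hofmann, Kenig, Mayboroda and Pipher [HKMP] in general.

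Hofmann, Le and Morris [HLM] treated $w\in A_2(\mathbb R^n)$, $n\ge2$. They proved a Carleson measure estimate, the $A_\infty$ property of elliptic measure, and solvability. They left uniqueness open in general.

Later work allows an antisymmetric part in BMO when $w=1$ [HLMP, PPU]. There is also a theory of elliptic measure, with criteria for solvability, for general degenerate operators [DFM, CY, Ma]. To my knowledge, $A_2$ has remained the largest class of weights for which the theorem of [HLM] is known.

The obstacle is the Kato square root estimate. It is known in the following settings:

- on $\mathbb R^n$ [AHLMT], also with $A_2$ weights [CR], and on certain Lie groups [BEM];
- in inhomogeneous form, on manifolds with bounds on Ricci curvature and injectivity radius [BM, AMR];
- on cylinders $\mathbb R^k\times M$, with $M$ closed and with $A_2$ weights, by Brocchi and Rosén [BR].

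The last result addresses McIntosh's question of which manifolds admit the homogeneous estimate.

### Setting

Write $\langle f\rangle_E$ for the $\mu$-average of $f$ on $E$, and $\langle f\rangle_{E,\nu}$ for the average with respect to another measure $\nu$.

A *PI space* is a complete, unbounded, geodesic metric space $X$ with a Borel measure $\mu$ and a linear map $\nabla$ from locally Lipschitz functions to measurable $\mathbb R^N$-valued functions. We require a constant $C_0\geq1$ such that
$$0<\mu(2B)\le C_0\mu(B)<\infty,\qquad |\nabla f|\le C_0\operatorname{Lip}f\ \text{ a.e.},\qquad \langle|f-\langle f\rangle_B|\rangle_B\le C_0r\langle|\nabla f|^2\rangle_{C_0B}^{1/2}$$
for all $f$ and all open balls $B$ of radius $r$. Here $\operatorname{Lip}f$ is the pointwise Lipschitz constant. Let $W$ be the completion of $\operatorname{Lip}_c(X)$ in the norm $\|f\|_2+\|\nabla f\|_2$.

Examples include:

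- $\mathbb R^n$ with $d\mu=w\,dx$ for any 2-admissible weight $w$ [HKM]. All $A_2$ weights are 2-admissible. For $n\ge 2$, so is $|x|^\beta$ for every $\beta>-n$, although it is in $A_2$ only for $\beta<n$. So is $J_F^{1-2/n}$ for quasiconformal $F$.
- Complete noncompact manifolds with nonnegative Ricci curvature, with $\nabla$ written in a measurable orthonormal frame.
- Carnot groups with the horizontal gradient.

Fix $\gamma\in(-1,1)$ and put
$$Y=X\times\mathbb R,\quad Y_+=X\times(0,\infty),\quad D=(\nabla,\partial_t),\quad dm=|t|^\gamma d\mu\,dt,\quad T(x,r)=B(x,r)\times(0,r).$$
Let $A=A(x)$ be a real measurable $(N+1)\times(N+1)$ matrix with $A\xi\cdot\xi\ge\lambda|\xi|^2$ and $|A|\le\Lambda$, where $\lambda>0$. A *solution* in an open set $O\subset Y$ is a function $u\in W_{\rm loc}(O)$ with
$$\int ADu\cdot D\phi\,dm=0\qquad(\phi\in\operatorname{Lip}_c(O)).$$
For a *subsolution*, the integral is $\le0$ whenever $\phi\ge0$. In weighted $\mathbb R^n$ the equation is $\operatorname{div}(t^\gamma wA\nabla u)=0$.

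Set $N_*u(x)=\sup\{|u(y,t)|:\operatorname{dist}(x,y)<t\}$. The elliptic measure $\omega^Z$, for $Z\in Y_+$, is constructed in Section 5.

### Results

**Theorem 1.** *Let $X$ be a PI space. There are $C<\infty$ and $p_0\in(1,\infty)$, depending only on $C_0,N,\lambda,\Lambda,\gamma$, such that the following hold.*

*(a) Every bounded solution in $Y_+$ satisfies, for every ball $B$ of radius $r$,*
$$\int_0^r\!\!\int_B|Du|^2\,t\,d\mu\,dt\le C\|u\|_\infty^2\,\mu(B).$$

*(b) We have $d\omega^Z=k^Zd\mu$. For $B=B(x,r)$ and $Z\notin T(x,2r)$,*
$$\langle(k^Z)^{p_0'}\rangle_B^{1/p_0'}\le C\langle k^Z\rangle_B .$$

*(c) Let $p_0<p<\infty$ and $f\in L^p(\mu)$. There is exactly one solution $u$ in $Y_+$ such that $N_*u\in L^p(\mu)$ and $u\to f$ non-tangentially a.e. It satisfies $\|N_*u\|_p\le C_p\|f\|_p$, and $u(\cdot,t)\to f$ in $L^p(\mu)$.*

Part (b) is the reverse Hölder form of the $A_\infty$ property. The main theorem of [HLM] is the case $X=\mathbb R^n$, $w\in A_2$, $\gamma=0$, without uniqueness. No single $p$ works for all $A$, even in the unweighted half-plane [KKoPT].

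**Theorem 2.** *Let $X$ be a PI space. Let $a$ be a complex measurable $N\times N$ matrix with $\operatorname{Re}a\xi\cdot\bar\xi\ge\lambda|\xi|^2$ and $|a|\le\Lambda$. Let $L=\nabla^*a\nabla$ be the operator on $L^2(\mu)$ given by the form $\mathfrak a(f,g)=\int a\nabla f\cdot\overline{\nabla g}\,d\mu$ on $W$. Then*
$$\int_0^\infty\|t(1+t^2L)^{-1}\nabla^*F\|_2^2\,\frac{dt}t\le C\|F\|_2^2\qquad(F\in L^2(\mu;\mathbb C^N)).\tag{1.1}$$
*Moreover $\operatorname{Dom}(L^{1/2})=W$ and $\|L^{1/2}f\|_2\approx\|\nabla f\|_2$. The constants depend only on $C_0,N,\lambda,\Lambda$.*

In particular, the homogeneous Kato estimate holds on every complete noncompact manifold with nonnegative Ricci curvature.

On a complete manifold $M$, doubling and the Poincaré inequality together are equivalent to the scale-invariant Harnack inequality on $M\times\mathbb R$ [HS]. In that setting, our hypothesis is exactly what Harnack's inequality requires.

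### Method and credit

The usual proof of the Kato estimate compares gradients with constant vector fields, which a PI space does not have. We use instead finite *frames* of harmonic functions, and argue by downward induction on the size of the frame. If a function is not well described by a given frame, its residual enlarges the frame. The Poincaré inequality limits how large frames can be. This induction is the main new idea.

Several ingredients come from elsewhere.

- The sector and stopping-time argument in Step 4 of Section 3 is that of [AHLMT].
- The dimension bound in Lemma 3.3 is in the style of [CM, Kl].
- Our coefficients $\beta$ are variants of Dorronsoro's [Do]. See [Q] for harmonic versions on metric spaces.
- The integrations by parts in Section 4 descend from [HKMP, HLM, AEN]. We use globally bounded correctors, so no sawtooth domains are needed.
- The passage from (a) to (b) follows [KKiPT], with random signs as in [GMT].

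## 2. Standard tools

Implicit constants depend only on $C_0,N,\lambda,\Lambda,\gamma$ unless stated otherwise. For $E\subset X$, let $W_0(E)$ be the closure in $W$ of the Lipschitz functions compactly supported in the interior of $E$. Its elements and their gradients vanish a.e. outside $E$. We call $h$ *harmonic in $E$* if $\int\nabla h\cdot\overline{\nabla\phi}\,d\mu=0$ for all $\phi\in W_0(E)$.

**Sobolev calculus** [Ch, FHK, BB]. The gradient is closable and obeys the product and chain rules. The space $W$ is the Newtonian space, and $|\nabla f|$ is comparable to the minimal weak upper gradient. Also $\mu(X)=\infty$.

By the Keith–Zhong theorem [KZ] and the Sobolev–Poincaré inequality, there is $q\in(1,2)$ such that
$$\langle|f-\langle f\rangle_B|^2\rangle_B^{1/2}\lesssim r\langle|\nabla f|^q\rangle_B^{1/q},\qquad\|\phi\|_2\lesssim r\|\nabla\phi\|_2\quad(\phi\in W_0(B)).\tag{2.1}$$
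Caccioppoli's inequality, (2.1) and Gehring's lemma give $q_+>2$ such that
$$\langle|\nabla h|^{q_+}\rangle_B^{1/q_+}\lesssim\langle|\nabla h|^2\rangle_{2B}^{1/2}\qquad\text{if $h$ is harmonic in }4B.\tag{2.2}$$

**Dyadic cubes** [HK]. There are boundedly many systems of nested Borel partitions of $X$ into "cubes", with the following properties. A cube $Q$ of generation $k\in\mathbb Z$ has size $\ell(Q)=C\theta^k$, and
$$B(z_Q,c\,\ell(Q))\subset Q\subset\widehat Q:=B(z_Q,\ell(Q)).$$
Every ball of radius $r$ lies in a cube of one of the systems with $\ell(Q)\approx r$. We take $\theta$ small, so that cubes of different generations are different sets.

Fix $j_0$ so large that the descendant $Q^\circ$ of $Q$ which lies $j_0$ generations down and contains $z_Q$ satisfies $4\widehat{Q^\circ}\subset Q$. Then $\mu(Q^\circ)\approx\mu(Q)$.

We use the dyadic Carleson embedding theorem for a locally finite measure $\nu$. Suppose $c_Q\ge0$ and $\sum_{Q\in\mathcal F,Q\subset S}c_Q\le K\nu(S)$ for all $S\in\mathcal F$. Then for $p>1$ and every cube $R$,
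$$\sum_{Q\in\mathcal F,\,Q\subset R}c_Q\langle|F|\rangle_{Q,\nu}^p\le C_pK\int_R|F|^p\,d\nu.$$

**De Giorgi–Nash–Moser theory.** Give $Y$ the maximum metric. Since $|t|^\gamma\in A_2(\mathbb R)$, Fubini's theorem shows that $(Y,m,D)$ is a PI space. Solutions are quasiminimizers, and subsolutions belong to a De Giorgi class. Hence the following facts hold for every real elliptic matrix [KS, Bj]. For weighted $\mathbb R^n$, see also [HKM, Chapters 3 and 6].

- Solutions are locally Hölder continuous, and nonnegative solutions satisfy Harnack's inequality. Locally bounded pointwise limits of solutions are solutions.
- A solution that takes Lipschitz data on $\{t=0\}$ in the Sobolev sense takes these data continuously.
- For a ball $\mathbf B\subset Y$ and $p>0$, a subsolution $v\ge0$ in $2\mathbf B$ satisfies
$$\sup_{\mathbf B}v\le C_p\langle v^p\rangle_{2\mathbf B,m}^{1/p}.\tag{2.3}$$
- There is $\alpha>0$ with the following property. If $v\ge0$ is a subsolution in $B(x,r)\times(-r,r)$ that vanishes for $t\le0$, then
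$$\sup_{T(x,\rho)}v\lesssim(\rho/r)^\alpha\sup_{T(x,r)}v\qquad(0<\rho\le r).\tag{2.4}$$

We also use a gluing principle: a continuous $v\ge0$ that is a subsolution in $\{v>0\}$ is a subsolution. Indeed $(v-\varepsilon)_+$ is locally a subsolution, and Caccioppoli's inequality lets $\varepsilon\to0$.

## 3. The Kato estimate

Functions in this section are complex-valued. For a ball $B$ of radius $r$, put
$$\beta(f,B)=r^{-1}\min\{\|f-h\|_{L^2(B)}:\ h\in L^2(B)\cap W_{\rm loc}(B),\ Lh=0\text{ weakly in }B\}.$$
The admissible $h$ form a closed subspace of $L^2(B)$, by Caccioppoli's inequality. Thus the minimum exists and $\beta(\cdot,B)$ is a seminorm.

Fix a dyadic system and $\kappa>0$. Constants may now depend on $\kappa$. For each cube $Q$ choose any ball $B_Q\subset Q$ of radius at least $\kappa\ell(Q)$. Write
$$\beta_Q(f)=\beta(f,B_Q),\qquad[f,g]_Q=\int_Q\nabla f\cdot\overline{\nabla g}\,d\mu,\qquad[f]_Q^2=[f,f]_Q.$$
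Taking $h=0$ or $h$ constant gives
$$\beta_Q(f)\lesssim\ell(Q)^{-1}\|f\|_{L^2(Q)},\qquad\beta_Q(f)^2\lesssim\mu(Q)\langle|\nabla f|^q\rangle_Q^{2/q}.\tag{3.1}$$

Call a family $\mathcal F$ of cubes *$K$-good* if
$$\sum_{Q\in\mathcal F,\,Q\subset R}\beta_Q(f)^2\le K[f]_R^2\qquad\text{for all cubes $R$ and all }f\in W.$$
It suffices to check this for finite subfamilies. A union of $K$-good families that lie in pairwise disjoint cubes is $K$-good.

**Proposition 3.1.** *The family of all cubes is $C$-good.*

### 3.1. Preparations

Let $P_Qf$ be the orthogonal projection of $f$ onto $W_0(Q)$ with respect to $[\cdot,\cdot]_Q$. Then $f-P_Qf$ is harmonic in $Q$. We claim that
$$\sum_{Q\subset R}\beta_Q(P_Qf)^2\lesssim[f]_R^2.\tag{3.2}$$

Let $p_k$ be the sum of $P_Qf$ over the cubes $Q\subset R$ of generation $k$. The fields $\nabla p_k$ are orthogonal projections of $1_R\nabla f$ onto decreasing subspaces. So the numbers $e_k=\|\nabla(p_k-p_{k+1})\|_2$ satisfy $\sum e_k^2\le[f]_R^2$.

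Applying (2.1) on each cube of generation $k$ gives $\|p_k-p_{k+1}\|_2\lesssim\theta^ke_k$ and $\|p_k\|_2\to0$. Hence
$$\theta^{-k}\|p_k\|_2\lesssim\sum_{j\ge k}\theta^{j-k}e_j.$$
Young's inequality and (3.1) give (3.2).

Call $\mathcal F$ *thin* if, for each $Q\in\mathcal F$, the cubes of $\mathcal F$ contained in $Q^\circ$ cover at most half of the measure of $Q^\circ$.

**Lemma 3.2.** *Thin families are $C$-good.*

*Proof.* Let $G_Q$ be the uncovered part of $Q^\circ$, so $\mu(G_Q)\gtrsim\mu(Q)$. A point of $G_Q$ lies in no cube of $\mathcal F$ that is $j_0$ or more generations below $Q$. So the sets $G_Q$ have overlap at most $j_0$, and $\sum_{Q\in\mathcal F,Q\subset S}\mu(Q)\lesssim\mu(S)$. Now use (3.1) and Carleson embedding with exponent $2/q$. ∎

A *$(d,M)$-frame* for $\mathcal F$ is a tuple $u=(u_1,\dots,u_d)\in W^d$, harmonic in every $Q\in\mathcal F$, such that
$$M^{-1}|z|^2\mu(Q)\le[z\cdot u]_Q^2\le M|z|^2\mu(Q)\qquad(z\in\mathbb C^d,\ Q\in\mathcal F).$$
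Consider the statement

$(G_d)$: *There is $K_d$ such that every family with a $(d,2)$-frame is $K_d$-good.*

Every family has the empty frame, so $(G_0)$ is Proposition 3.1.

Note that $(G_d)$ implies that families with a $(d,M)$-frame are $C(d,M)K_d$-good. Indeed, the normalized Gram matrices of the frame lie in the compact set $\{M^{-1}\le G\le M\}$. This set is covered by $C(d,M)$ sets of the form $\{G_i/2<G<2G_i\}$. Split the family accordingly. On each piece, a linear change of $u$ gives a $(d,2)$-frame.

**Lemma 3.3.** *$(G_{d_0})$ holds for some $d_0$ depending only on the PI constants.*

*Proof.* By Lemma 3.2, it suffices to bound $d$ when $\mathcal F$ has a $(d,2)$-frame and is not thin. Take $Q\in\mathcal F$ at which thinness fails. Sum the frame inequality over the maximal cubes of $\mathcal F$ in $Q^\circ$. For every $h=z\cdot u$, this gives
$$[h]_{Q^\circ}^2\ge\tfrac14|z|^2\mu(Q^\circ)\ge c[h]_Q^2,$$
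with $c$ independent of $d$.

Let $B=\widehat{Q^\circ}$ have radius $r$, and recall that $4B\subset Q$. Cover $2B$ by at most $n(\varepsilon)$ balls of radius $\varepsilon r$ inside $4B$, with overlap bounded independently of $\varepsilon$. If $d>n(\varepsilon)$, there is $z\ne0$ such that $h$ has mean zero on each of these balls. The Caccioppoli and Poincaré inequalities then give
$$[h]_{Q^\circ}^2\lesssim r^{-2}\int_{2B}|h|^2\,d\mu\lesssim\varepsilon^2[h]_Q^2.$$
Since $[h]_Q>0$, this is impossible for a fixed small $\varepsilon$. ∎

### 3.2. The induction: $(G_{d+1})$ implies $(G_d)$

Assume $(G_{d+1})$. Let $\mathcal F$ be a finite family with a $(d,2)$-frame $u$. Constants may now depend on $d$ and $K_{d+1}$.

Let $U$ be the span of the $u_i$. For $Q\in\mathcal F$, let $E_Qf\in U$ be the $[\cdot,\cdot]_Q$-orthogonal projection of $f$ onto $U$. Define the seminorm
$$\rho_Q(f)=\beta_Q(f-E_Qf).$$
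It vanishes on $U$ and depends only on $f$ and $\nabla f$ in $Q$. Since $u$ is harmonic in $Q$, the projection $E_Q$ vanishes on $W_0(Q)$. In particular $\rho_Q(P_Qf)=\beta_Q(P_Qf)$.

**Step 1: the component in $U$.** Put
$$\varrho=1+\sum_i|\nabla u_i|^2,\qquad d\nu=\varrho\,d\mu,\qquad Jf=\varrho^{-1}(\nabla f\cdot\overline{\nabla u_i})_{i=1}^d,\qquad\pi_Q(f)=\langle Jf\rangle_{Q,\nu}.$$
Then $\int_R|Jf|^2d\nu\le[f]_R^2$. For $Q\in\mathcal F$ we have
$$\nu(Q)\approx\mu(Q),\qquad\pi_Q(E_Qf)=\pi_Q(f),\qquad|\pi_Q(z\cdot u)|\approx|z|.$$
So $\pi_Q:U\to\mathbb C^d$ is a bijection. Let
$$\Gamma_Q=\max\{\beta_Q(v):v\in U,\ |\pi_Q(v)|\le1\}.$$
Then $\Gamma_Q\lesssim\sum_i\beta_Q(u_i)$ and $\beta_Q(E_Qf)\le\Gamma_Q|\pi_Q(f)|$.

Suppose that a subfamily $\mathcal G\subset\mathcal F$ satisfies
$$\sum_{Q\in\mathcal G,\,Q\subset S}\Gamma_Q^2\lesssim\nu(S)\qquad(S\in\mathcal G).\tag{3.3}$$
Then Carleson embedding gives, for all $R$ and $f$,
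$$\sum_{Q\in\mathcal G,\,Q\subset R}\beta_Q(E_Qf)^2\lesssim[f]_R^2.\tag{3.4}$$
If $\mathcal G$ is $C$-good, then testing on the $u_i$ shows that (3.3) holds. Consequently,
$$\sum_{Q\in\mathcal G,\,Q\subset R}\rho_Q(f)^2\lesssim[f]_R^2\qquad\text{for every $C$-good }\mathcal G\subset\mathcal F.\tag{3.5}$$

**Step 2: enlarging the frame.** *Let $S\in\mathcal F$, and let $h\in W$ be harmonic in $S$. There is a collection $\operatorname{ch}(S)\subset\mathcal F$ of disjoint proper subcubes of $S$ such that*
$$\sum_{S'\in\operatorname{ch}(S)}[h-E_{S'}h]_{S'}^2\le\tfrac14[h]_S^2,\tag{3.6}$$
*and such that the family*
$$\mathcal F_S=\{Q\in\mathcal F:\ Q\subset S,\ Q\text{ lies in no }S'\in\operatorname{ch}(S)\}$$
*is $C$-good.*

Let $V$ range over the maximal cubes with $4\widehat V\subset S$. These are proper subcubes of $S$. On $2\widehat V$, the distance to $X\setminus S$ is comparable to $\ell(V)$, so the balls $2\widehat V$ have bounded overlap. Put
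$$m_V^2=\frac1{\mu(V)}\int_{2\widehat V}|\nabla h|^2d\mu,\qquad\text{so that}\qquad\sum_Vm_V^2\mu(V)\lesssim[h]_S^2.$$
In each $V$, select the maximal cubes $Q\in\mathcal F$, $Q\subset V$, for which
$$[h-E_Qh]_Q^2\le\varepsilon m_V^2\mu(Q)\qquad\text{or}\qquad[h]_Q^2>\varepsilon^{-1}m_V^2\mu(Q).$$
The selected cubes form $\operatorname{ch}(S)$.

In $V$, the cubes of the first kind contribute at most $\varepsilon m_V^2\mu(V)$ to the left side of (3.6). The cubes of the second kind have total measure at most $\varepsilon\mu(V)$. By (2.2) and Hölder's inequality, they contribute at most $C\varepsilon^{1-2/q_+}m_V^2\mu(V)$. A fixed small $\varepsilon$ therefore gives (3.6).

Now let $Q\in\mathcal F_S$ lie in some $V$. Both selection conditions fail for $Q$, and in particular $m_V>0$. For $z\in\mathbb C^d$ and $\zeta\in\mathbb C$,
$$\max\Big(\sqrt\varepsilon\,|\zeta|,\ \frac{|z|}{\sqrt2}-\frac{|\zeta|}{\sqrt\varepsilon}\Big)\le\frac{[z\cdot u+\zeta h/m_V]_Q}{\mu(Q)^{1/2}}\le\sqrt2\,|z|+\frac{|\zeta|}{\sqrt\varepsilon}.$$
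So $(u,h/m_V)$ is a $(d+1,M)$-frame for the cubes of $\mathcal F_S$ in $V$, with $M=M(\varepsilon)$. By $(G_{d+1})$ these cubes form a $C$-good family. So does their union over the disjoint cubes $V$.

The remaining cubes of $\mathcal F_S$ lie in no $V$. They form a thin family, because for every $Q\subset S$ the cube $Q^\circ$ lies in some $V$. Lemma 3.2 completes Step 2.

**Step 3: the component orthogonal to $U$.** *For all $R$ and $f$,*
$$\sum_{Q\in\mathcal F,\,Q\subset R}\rho_Q(f)^2\lesssim[f]_R^2.\tag{3.7}$$

For $S\in\mathcal F$ put $h_S=f-P_Sf-E_Sf$. This function is harmonic in $S$, and $[h_S]_S$ is the $[\cdot]_S$-distance from $f$ to $U+W_0(S)$.

Start with the maximal cubes of $\mathcal F$ in $R$. Apply Step 2 to each such $S$ with $h=h_S$, and repeat on the selected cubes. Let $\mathcal S$ be the finite collection of all cubes obtained. The families $\mathcal F_S$, $S\in\mathcal S$, partition the cubes of $\mathcal F$ in $R$.

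Put $f_S=P_Sf-\sum_{S'\in\operatorname{ch}(S)}P_{S'}f$. By orthogonality,
$$[f_S]_S^2=[P_Sf]_S^2-\sum_{S'\in\operatorname{ch}(S)}[P_{S'}f]_{S'}^2 .$$
The sum over $S$ telescopes, so $\sum_{S\in\mathcal S}[f_S]_S^2\le[f]_R^2$. We also have
$$f=(h_S+f_S)+E_Sf+\sum_{S'\in\operatorname{ch}(S)}P_{S'}f.\tag{3.8}$$
Restrict (3.8) to one cube $S'$. The description of $[h_{S'}]_{S'}$ as a distance gives
$$[h_{S'}]_{S'}\le[h_S-E_{S'}h_S]_{S'}+[f_S]_{S'}.$$
By (3.6),
$$\sum_{S'\in\operatorname{ch}(S)}[h_{S'}]_{S'}^2\le\tfrac12[h_S]_S^2+2[f_S]_S^2.$$
The initial cubes contribute at most $[f]_R^2$. Summing over $S$ therefore yields $\sum_{\mathcal S}[h_S]_S^2\le6[f]_R^2$. Hence the functions $g_S=h_S+f_S$ satisfy
$$\sum_{S\in\mathcal S}[g_S]_S^2\lesssim[f]_R^2.\tag{3.9}$$

Let $Q\in\mathcal F_S$. Each $S'\in\operatorname{ch}(S)$ either lies in $Q$ or is disjoint from $Q$. By (3.8), the function $(I-P_Q)(f-g_S)$ agrees on $Q$, together with its gradient, with $E_Sf\in U$. So $\rho_Q$ vanishes on it, and
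$$\rho_Q(f)\le\rho_Q(g_S)+\beta_Q(P_Qg_S)+\beta_Q(P_Qf).$$
Square and sum over $Q\in\mathcal F_S$. By (3.5) and (3.2), the first two terms contribute at most $C[g_S]_S^2$. Now sum over $S$, using (3.9), and use (3.2) on $R$ for the last term. This proves (3.7).

If $d=0$, then $\rho_Q=\beta_Q$ and the induction step is complete. Assume from now on that $d\ge1$.

**Step 4: (3.3) holds for $\mathcal G=\mathcal F$.** Apply the Hahn–Banach theorem to the seminorm $\beta_Q$ on $U$, at a vector where $\Gamma_Q$ is attained. This gives a unit vector $\xi_Q\in\mathbb C^d$ with
$$\Gamma_Q|\pi_Q(f)\cdot\bar\xi_Q|\le\beta_Q(E_Qf)\qquad(f\in W).\tag{3.10}$$
Let $\varepsilon\le1/4$ be a constant to be fixed below. By compactness of the unit sphere, it suffices to fix a unit vector $\xi$ and estimate the sum over the cubes with $|\xi_Q-\xi|\le\varepsilon$.

Given $S\in\mathcal F$, take $v\in U$ with $\pi_S(v)=\xi$. By the Lax–Milgram theorem there is $\psi\in v+W_0(S)$ with $\mathfrak a(\psi,\phi)=0$ for all $\phi\in W_0(S)$. It satisfies
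$$\pi_S(\psi)=\xi,\qquad[\psi]_S^2\le C_1^2\nu(S),\qquad\beta_Q(\psi)=0\quad(Q\subset S).$$
Select the maximal cubes $Q\in\mathcal F$, $Q\subset S$, for which
$$\operatorname{Re}\pi_Q(\psi)\cdot\bar\xi<\tfrac12\qquad\text{or}\qquad|\pi_Q(\psi)|>\frac1{4\varepsilon}.$$
Let $O_1$ and $O_2$ be the unions of the selected cubes of the two kinds. Then $\nu(O_2)\le16\varepsilon^2C_1^2\nu(S)$. Also
$$\nu(S)=\operatorname{Re}\int_SJ\psi\cdot\bar\xi\,d\nu\le\tfrac12\nu(S)+C_1\nu(S)^{1/2}\nu(S\setminus O_1)^{1/2},$$
so $\nu(S\setminus O_1)\ge\nu(S)/(4C_1^2)$. Fix $\varepsilon$ so small that
$$\nu(O_1\cup O_2)\le\Big(1-\frac1{8C_1^2}\Big)\nu(S).$$

Suppose $Q\in\mathcal F$ lies in $S$, lies in no selected cube, and has $|\xi_Q-\xi|\le\varepsilon$. Then $|\pi_Q(\psi)\cdot\bar\xi_Q|\ge1/4$. Since $\beta_Q(\psi)=0$, (3.10) gives
$$\Gamma_Q\le4\beta_Q(E_Q\psi)=4\rho_Q(\psi).$$
By (3.7), the sum of $\Gamma_Q^2$ over these cubes is at most $C\nu(S)$. Repeat the construction in each selected cube and sum the geometric series. This proves (3.3) for $\mathcal F$.

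Finally, $\beta_Q(f)\le\rho_Q(f)+\beta_Q(E_Qf)$, so (3.7) and (3.4) give $(G_d)$. Descending from Lemma 3.3 to $d=0$ proves Proposition 3.1. ∎

### 3.3. Proof of Theorem 2

Let $f\in W$ and $r=2^{-k}$. Take balls $B_i$ of radius $r$ centred at the points of a maximal $r$-separated set. Put $\varepsilon_k^2=\sum_i\beta(f,8B_i)^2$.

Assign each $8B_i$ to a cube of comparable size that contains it, in one of the dyadic systems. Over all $k$ and $i$, each cube receives boundedly many balls. So Proposition 3.1 gives
$$\sum_k\varepsilon_k^2\lesssim\|\nabla f\|_2^2.$$

Let $h_i$ be the minimizer for $\beta(f,8B_i)$. Let $\{\chi_i\}$ be a $C/r$-Lipschitz partition of unity subordinate to $\{2B_i\}$, and set $h=\sum\chi_ih_i$. Then $\|f-h\|_2\lesssim r\varepsilon_k$.

On $2B_j$ we have $h-h_j=\sum_i\chi_i(h_i-h_j)$. If $2B_i$ meets $2B_j$, then $L(h_i-h_j)=0$ in $4B_j$. Caccioppoli's inequality gives
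$$\sum_j\|\nabla(h-h_j)\|_{L^2(2B_j)}^2\lesssim\varepsilon_k^2.$$
Together with (2.1), it also gives $\|\nabla h_j\|_{L^2(2B_j)}\lesssim\|\nabla f\|_{L^2(8B_j)}$. Thus $h\in W$, and for $\phi\in W$,
$$|\mathfrak a(h,\phi)|=\Big|\sum_j\mathfrak a(h-h_j,\chi_j\phi)\Big|\lesssim\varepsilon_k\big(\|\nabla\phi\|_2+r^{-1}\|\phi\|_2\big).$$

Let $r/2<t\le r$. The function $v=h-(1+t^2L)^{-1}h$ satisfies $\|v\|_2^2+t^2\mathfrak a(v,v)=t^2\mathfrak a(h,v)$, so $\|v\|_2\lesssim t\varepsilon_k$. The resolvent is a contraction on $L^2$. Therefore
$$\|t(1+t^2L)^{-1}\nabla^*a\nabla f\|_2=t^{-1}\|f-(1+t^2L)^{-1}f\|_2\lesssim\varepsilon_k.$$
This proves (1.1) for $F=a\nabla f$.

For general $F$, the Lax–Milgram theorem gives $G$ in the $L^2$-closure of $\nabla W$ with $\nabla^*(aG)=\nabla^*F$ and $\|G\|_2\le\|F\|_2/\lambda$. Approximating $G$ by gradients and using Fatou's lemma proves (1.1).

The operator $L$ is injective and maximal accretive. Hence, by [Mc],
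$$\|g\|_2^2\approx\int_0^\infty\|tL^{1/2}(1+t^2L)^{-1}g\|_2^2\,\frac{dt}t.$$
With $g=L^{1/2}f$ we obtain $\|L^{1/2}f\|_2\lesssim\|\nabla f\|_2$ on $\operatorname{Dom}(L)$, and then on $W$ by density. The same holds for $L^*$. For $f\in\operatorname{Dom}(L)$ it follows that
$$\lambda\|\nabla f\|_2^2\le|(L^{1/2}f,(L^*)^{1/2}f)|\lesssim\|L^{1/2}f\|_2\|\nabla f\|_2.$$
Since $\operatorname{Dom}(L)$ is a core for $L^{1/2}$, Theorem 2 follows. ∎

## 4. The Carleson measure estimate

From now on all functions and coefficients are real. In this section, $\int$ is taken with respect to $d\mu$, and $\iint$ with respect to $d\mu\,dt$.

**Lemma 4.1 (correctors).** *Let $a$ be real and elliptic, and let $F\in L^2\cap L^\infty$. For $s>0$, let $g_s\in W$ solve*
$$s^{-2}\int g_s\phi+\int(a\nabla g_s+F)\cdot\nabla\phi=0\qquad(\phi\in W).\tag{4.1}$$
*Then $\|\nabla g_s\|_2\lesssim\|F\|_2$ and $\|g_s/s\|_\infty+\|\partial_sg_s\|_\infty\lesssim\|F\|_\infty$. Moreover,*
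$$\int_0^\infty\big(\|g_s/s\|_2^2+\|\partial_sg_s\|_2^2+\|s\nabla\partial_sg_s\|_2^2\big)\frac{ds}s\lesssim\|F\|_2^2.$$

*Proof.* Testing with $g_s$ gives the first bound. The map $s\mapsto g_s=-s^2(1+s^2L)^{-1}\nabla^*F$ is smooth into $W$, and
$$(1+s^2L)\partial_sg_s=2g_s/s.\tag{4.2}$$
So $\|\partial_sg_s\|_2+\|s\nabla\partial_sg_s\|_2\lesssim\|g_s/s\|_2$. The integral estimate now follows from (1.1).

For the supremum bounds, assume $\|F\|_\infty=1$ and fix $x\in X$. Test (4.1) with $g_s\psi^2$, where $\psi=e^{-\varepsilon\operatorname{dist}(x,\cdot)/s}$ and $\varepsilon$ is small. After absorbing terms we get
$$\int g_s^2\psi^2\lesssim s^2\int\psi^2\lesssim s^2\mu(B(x,s)).$$
Thus $\langle g_s^2\rangle_{B(x,2s)}\lesssim s^2$.

On $X\times(-\infty,0)$ consider
$$v(y,t)=g_s(y)+t,\qquad\widetilde A=\begin{pmatrix}a&F\\-F^T&1\end{pmatrix}.$$
The matrix $\widetilde A$ is elliptic, and the last component of $\widetilde ADv$ does not depend on $t$. So
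$$\iint\widetilde ADv\cdot D\phi=-s^{-2}\iint g_s\phi$$
for compactly supported $\phi$. We have $g_s>0$ wherever $v>0$. Test with $\phi\min(jv_+,1)$, where $\phi\ge0$, and let $j\to\infty$. This shows that $v_+$ is a subsolution for $\widetilde A$, with $\gamma=0$.

Apply (2.3) on the ball of radius $s$ about $(x,-3s)$. Since $v_+\le|g_s|$, we get $g_s\le Cs$ on $B(x,s)$. Replacing $F$ by $-F$ gives $|g_s|\le Cs$.

Finally, testing (4.2) with $(\pm\partial_sg_s-2\|g_s/s\|_\infty)_+$ gives $\|\partial_sg_s\|_\infty\le2\|g_s/s\|_\infty$. ∎

**Proof of Theorem 1(a).** Fix a ball $B$ of radius $r$, and write
$$A=\begin{pmatrix}a&b\\c^T&e\end{pmatrix}.$$
Let $g(\cdot,t)$ be the corrector for $(a^T,c1_{2B})$ at scale $s=\eta t$, where $\eta$ is fixed so small that $|g|\le t/4$. Let $h(\cdot,t)$ be the corrector for $(a,b1_{2B})$ at scale $s=t$.

Put $\dot g=\partial_tg$ and $\zeta=-(\eta t)^{-2}g$. For each $t$ and each $\phi\in W$,
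$$\int(a\nabla\phi\cdot\nabla g+1_{2B}\,c\cdot\nabla\phi)=\int\zeta\phi,\tag{4.3}$$
$$\int a\nabla\phi\cdot\nabla\dot g=\int(\partial_t\zeta)\phi,\tag{4.4}$$
$$-\int1_{2B}\,b\cdot\nabla\phi=t^{-2}\int h\phi+\int a\nabla h\cdot\nabla\phi.\tag{4.5}$$
Here (4.4) is the $t$-derivative of (4.3).

We have $|h|\lesssim t$ and $|\dot g|\lesssim1$. Testing (4.5) with $h\dot g^2$ gives
$$\int\dot g^2|\nabla h|^2\lesssim\int(\dot g^2+t^2|\nabla\dot g|^2).$$
Define
$$H=|g/t|+|h/t|+|\dot g|+t|\nabla\dot g|+|\dot g||\nabla h|.$$
By Lemma 4.1 and the definition of $\zeta$,
$$\iint\frac{H^2}t\lesssim\mu(B),\qquad|t\zeta|+|t^2\partial_t\zeta|\lesssim H.\tag{4.6}$$

Put
$$\tau=t^{-\gamma}\Big(\frac t{1-\gamma}+g\Big),\qquad V=t^\gamma D\tau=\big(\nabla g,\ 1+\dot g-\gamma g/t\big).$$
Then $t^\gamma\tau\approx t$, and $\int_{2B}|V(\cdot,t)|\lesssim\mu(B)$ for every $t$.

*Claim.* Let $v$ be a bounded Sobolev function with compact support in $2B\times(0,\infty)$. Then
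$$\Big|\iint ADv\cdot V\Big|\lesssim\mu(B)^{1/2}\Big(\iint t|Dv|^2\Big)^{1/2}+\mu(B)\|v\|_\infty.\tag{4.7}$$

Since $\iint e\,\partial_tv=0$, the integral on the left equals $I_1+I_2+I_3$, where
$$I_1=\iint(a\nabla v\cdot\nabla g+c\cdot\nabla v),\qquad I_2=\iint\partial_tv\;b\cdot\nabla g,$$
$$I_3=\iint(c\cdot\nabla v+e\,\partial_tv)(\dot g-\gamma g/t).$$
Clearly $|I_3|\lesssim\iint H|Dv|$.

By (4.3), an integration by parts in $t$, and (4.4),
$$I_1=\iint\zeta v=-\iint t\zeta\,\partial_tv-\iint t\,a\nabla v\cdot\nabla\dot g.$$
So $|I_1|\lesssim\iint H|Dv|$.

For $I_2$, integrate by parts in $t$ and use (4.5) with $\phi=v\dot g$:
$$I_2=-\iint v\,b\cdot\nabla\dot g=\iint\dot g\,b\cdot\nabla v+\iint t^{-2}hv\dot g+\iint a\nabla h\cdot\nabla(v\dot g).$$
In the last integral, write
$$a\nabla h\cdot\nabla(v\dot g)=\dot g\,a\nabla h\cdot\nabla v-h\,a\nabla v\cdot\nabla\dot g+a\nabla(hv)\cdot\nabla\dot g.$$
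By (4.4), the final term has the same integral as $hv\,\partial_t\zeta$. All these test functions are admissible, because $W\cap L^\infty$ is an algebra. Hence
$$|I_2|\lesssim\iint H|Dv|+\|v\|_\infty\iint\frac{H^2}t.$$
The Cauchy–Schwarz inequality and (4.6) prove the claim.

Now let $u$ be a solution with $|u|\le1$. For $0<\varepsilon<r/2$, take a product cutoff $\Psi$ with $0\le\Psi\le1$ that equals $1$ on $B\times(2\varepsilon,r)$ and has compact support in $2B\times[\varepsilon,2r]$. We may arrange that $|D\Psi|\lesssim r^{-1}+\varepsilon^{-1}1_{\{t<2\varepsilon\}}$. Then
$$\iint t|D\Psi|^2+\iint|D\Psi||V|\lesssim\mu(B).$$
Put
$$\mathcal E=\iint(ADu\cdot Du)\,t^\gamma\tau\Psi^2\approx\iint t|Du|^2\Psi^2<\infty.$$
Test the equation with $u\tau\Psi^2$. With $v=u^2\Psi^2$, this gives
$$\mathcal E=-\frac12\iint ADv\cdot V+\iint u^2\Psi\,AD\Psi\cdot V-2\iint u\,t^\gamma\tau\Psi\,ADu\cdot D\Psi.$$
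We have $\iint t|Dv|^2\lesssim\mathcal E+\mu(B)$. So (4.7) yields
$$\mathcal E\lesssim\mu(B)+\mu(B)^{1/2}\mathcal E^{1/2}.$$
Thus $\mathcal E\lesssim\mu(B)$, and we let $\varepsilon\to0$. ∎

## 5. Elliptic measure

The results of this section are classical in Euclidean settings. We include proofs for PI spaces.

**Lemma 5.1.** *Let $v\ge0$ be a continuous subsolution on $Y$ that vanishes for $t\le0$. Then $v=0$ if any one of the following holds:*

1. *$v$ is bounded;*
2. *$\int t^{-2}v^2\,dm<\infty$;*
3. *$\sup_t\|v(\cdot,t)\|_p<\infty$ for some $p<\infty$.*

*Proof.* In case 1, let $r\to\infty$ in (2.4).

In case 2, Caccioppoli's inequality and dominated convergence give
$$\int_{T(x,r)}|Dv|^2dm\lesssim\int_{\{t<2r\}}(t/r)^2\,t^{-2}v^2\,dm\to0\qquad(r\to\infty).$$
So $v$ is constant, and hence zero.

In case 3, (2.3) gives $\sup_{T(x,r)}v^p\le C\mu(B(x,r))^{-1}\sup_t\|v(\cdot,t)\|_p^p\to0$. ∎

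**Construction.** Let $\dot W_0$ be the completion of $\operatorname{Lip}_c(Y_+)$ in the norm $\|D\phi\|_{L^2(m)}$. Since $\gamma<1$, Hardy's inequality gives $\int t^{-2}\phi^2dm\lesssim\int|D\phi|^2dm$ on this space.

For $f\in\operatorname{Lip}_c(X)$, put $\Phi=f(x)(1-t)_+$. The Lax–Milgram theorem gives a solution $u_f\in\Phi+\dot W_0$, and it takes the boundary values $f$ continuously. Since $(u_f-\sup f)_+\le|u_f-\Phi|$, gluing and Lemma 5.1(2) give $u_f\le\sup f$. Likewise $u_f\ge\inf f$.

By the Riesz representation theorem, $u_f(Z)=\int f\,d\omega^Z$ for a measure $\omega^Z$ of mass at most one. By Lemma 5.1(1), $u_f$ is the only bounded solution that takes the values $f$ continuously. So $\omega^Z$ is the usual elliptic measure.

We write $u_f(Z)=\int f\,d\omega^Z$ whenever the integral exists. By passing to bounded pointwise limits, $u_f$ is a solution for every bounded Borel $f$. By Harnack's inequality, the measures $\omega^Z$ are mutually absolutely continuous.

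Apply (2.4) to $1-u_f$, extended by zero, where $f$ is Lipschitz and $1_{B(x,r/2)}\le f\le1_{B(x,r)}$. Together with Harnack's inequality, this gives
$$1-\omega^{(x,t)}(B(x,r))\lesssim(t/r)^\alpha,\qquad\omega^{(x,r)}(B(x,r))\gtrsim1.\tag{5.1}$$
So $\omega^Z$ is a probability measure. If a bounded $f$ vanishes on an open set, then $u_f$ vanishes continuously there.

**Lemma 5.2.** *Let $u_1,u_2$ be positive solutions in $T(x,4r)$ that vanish continuously on $B(x,4r)\times\{0\}$. Then for $y\in B(x,r)$ and $0<t\le r$,*
$$u_1(y,t)\lesssim(t/r)^\alpha u_1(x,r),\qquad\frac{u_1(x,t)}{u_2(x,t)}\approx\frac{u_1(x,r)}{u_2(x,r)}.$$

*Proof.* Normalize so that $u_i(x,r)=1$. Harnack chains give $u_i(y,t)\lesssim(r/t)^M$ on $T(x,3r)$, for a fixed $M$. Apply (2.3) to the extension of $u_i$ by zero, with $p$ so small that $Mp<1+\gamma$. This gives $u_i\lesssim1$ on $T(y,r)$ for $y\in B(x,r)$. Then (2.4) gives the first estimate.

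For the second estimate we use the iteration of De Silva and Savin [DS]. Choose $c\in(0,1)$ so that nonnegative solutions in $T(y,4t)$ satisfy $u(y,t)\ge c\,u(y,2t)$. Let $v=Ku_1-u_2$ and $\delta\le1/8$. For $\rho\le r$, let $P(\rho,\varepsilon)$ be the statement
$$v\ge-\varepsilon\ \text{ on }T(x,\rho),\qquad v\ge2\varepsilon/c\ \text{ on }T(x,\rho)\cap\{t\ge\delta\rho\}.$$

Assume $P(\rho,\varepsilon)$. Harnack's inequality for $v+\varepsilon$ gives $v\ge\varepsilon$ on $T(x,\rho/2)\cap\{t\ge\delta\rho/2\}$. Next apply (2.3), with $p=1$, to $v_-$ extended by zero. This gives $v_-\le C\delta^{1+\gamma}\varepsilon$ on $T(x,\rho/2)$. So for a fixed small $\delta$, $P(\rho,\varepsilon)$ implies $P(\rho/2,c\varepsilon/2)$.

By the first estimate and Harnack's inequality, $P(r,C)$ holds for a fixed large $K$. Iterating gives $v(x,t)>0$ for $0<t<r$. Now exchange $u_1$ and $u_2$. ∎

**Lemma 5.3.** *If $E\subset B=B(x,r)$ is Borel and $Z\in Y_+\setminus T(x,2r)$, then*
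$$\omega^Z(E)\approx\omega^{(x,r)}(E)\,\omega^Z(B).$$

*Proof.* Call the two sides $u_1(Z)$ and $u_2(Z)$. We may assume both are positive. They are comparable at $(x,r)$ by (5.1), and they vanish continuously on $X\setminus\overline B$.

They are therefore comparable on $Y_+\cap\partial T(x,2r)$. This follows from Harnack's inequality where $t\ge r/4$, and from Lemma 5.2 where $t<r/4$.

So for large $C$, the function equal to $(u_1-Cu_2)_+$ on $Y_+\setminus T(x,2r)$ and to zero elsewhere is a bounded continuous subsolution. It vanishes by Lemma 5.1. The reverse inequality is proved in the same way. ∎

## 6. Proof of Theorem 1(b) and (c)

### Part (b)

Fix a cube $Q_0$ in any of the dyadic systems, and let $\sigma=\omega^{(z_{Q_0},2\ell(Q_0))}$. For a cube $S\subset Q_0$, put $Z_S=(z_S,\ell(S))$.

By (5.1) and Harnack's inequality, $\omega^{Z_S}$ gives mass $\gtrsim1$ to $S$ and to each child of $S$. So Lemma 5.3 gives
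$$\omega^{Z_S}(E)\approx\frac{\sigma(E)}{\sigma(S)}\qquad(E\subset S).\tag{6.1}$$
In particular, a subcube of $Q_0$ and its children have comparable $\sigma$-measure.

*Claim.* There is $\delta>0$ such that for all cubes $Q\subset Q_0$ and all Borel sets $E\subset Q$,
$$\sigma(E)<\delta\sigma(Q)\quad\Longrightarrow\quad\mu(E)\le\tfrac12\mu(Q).\tag{6.2}$$

Take $\delta=K^{-n}$, with $K$ and the integer $n$ to be chosen. By outer regularity, we may assume that $E$ is relatively open in $Q$.

For $1\le j\le n$, let $\mathcal S_j$ be the family of maximal cubes $S\subset Q$ with $\sigma(E\cap S)>K^{-j}\sigma(S)$, and let $O_j$ be their union. These cubes are proper subcubes of $Q$, and $E\subset O_1\subset\dots\subset O_n$.

Let $S\in\mathcal S_j$ with $j\ge2$. By maximality, $\sigma(E\cap S)\le CK^{-j}\sigma(S)$. So for a fixed large $K$,
$$\sigma(S\cap O_{j-1})\le K^{j-1}\sigma(E\cap S)\le\tfrac12\sigma(S).$$
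The sets $G_S=S\setminus O_{j-1}$ are pairwise disjoint over all such $j$ and $S$. By (6.1), the solutions $u_S(Z)=\omega^Z(G_S)$ satisfy $u_S(Z_S)\gtrsim1$.

Choose $y$ with $\operatorname{dist}(y,z_S)=3\ell(S)$, and let $x\in B(y,\ell(S))$. Harnack's inequality gives $u_S(x,\ell(S))\ge c$. The ball $B(x,\ell(S))$ misses $S$, so (5.1) gives $u_S(x,\varepsilon\ell(S))\le c/2$ for a fixed small $\varepsilon$. Apply the Cauchy–Schwarz inequality on the vertical segment between these two points, and integrate in $x$. We obtain
$$\mu(S)\lesssim\iint_{T(z_Q,5\ell(Q))}|\partial_tu_S|^2\,t\,d\mu\,dt.$$

Every finite sum $\sum\pm u_S$ is a solution bounded by $1$. Apply part (a) to it and average over the signs. The result is
$$(n-1)\mu(E)\le\sum_{j=2}^n\sum_{S\in\mathcal S_j}\mu(S)\lesssim\mu(Q).$$
A fixed large $n$ proves (6.2).

We conclude with the argument of Coifman and Fefferman [CF]. Taking complements in (6.2), we see that if $G\subset Q$ and $\mu(G)<\mu(Q)/2$, then $\sigma(G)\le(1-\delta)\sigma(Q)$. Let
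$$\mathcal M(x)=\sup_{x\in Q\subset Q_0}\frac{\sigma(Q)}{\mu(Q)},\qquad\Omega_j=\Big\{\mathcal M>K_1^j\,\frac{\sigma(Q_0)}{\mu(Q_0)}\Big\}.$$
For a fixed large $K_1$, the set $\Omega_{j+1}$ occupies less than half of the $\mu$-measure of each maximal cube defining $\Omega_j$. Hence $\sigma(\Omega_j)\le(1-\delta)^j\sigma(Q_0)$.

So $\mathcal M<\infty$ holds $\sigma$-a.e., which implies $d\sigma=k\,d\mu$ on $Q_0$, with $k\le\mathcal M$. For a fixed small $\epsilon>0$,
$$\int_{Q_0}k^{1+\epsilon}d\mu\le\int_{Q_0}\mathcal M^\epsilon d\sigma\lesssim\sigma(Q_0)\Big(\frac{\sigma(Q_0)}{\mu(Q_0)}\Big)^\epsilon.$$

Define $p_0$ by $p_0'=1+\epsilon$. Given $B=B(x,r)$, choose $Q_0\supset B$ with $\ell(Q_0)\approx r$. By Harnack's inequality, every $\omega^Z$ is absolutely continuous, and
$$\langle(k^{(x,r)})^{p_0'}\rangle_B^{1/p_0'}\lesssim\mu(B)^{-1}.\tag{6.3}$$
For $Z\notin T(x,2r)$, Lemma 5.3 gives $k^Z\approx\omega^Z(B)\,k^{(x,r)}$ on $B$. This proves (b). ∎

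### Part (c): existence

Let $f\ge0$ be bounded and Borel, and fix $(x,t)\in Y_+$. Put $B_j=B(x,2^{j+2}t)$. Split $f$ into $f_0=f1_{B_0}$ and $f_j=f1_{B_j\setminus B_{j-1}}$ for $j\ge1$.

Lemma 5.2 and Harnack's inequality give $u_{f_j}(x,t)\lesssim2^{-j\alpha}u_{f_j}(x,2^{j+2}t)$. By (6.3) and Hölder's inequality,
$$u_f(x,t)\lesssim\sum_{j\ge0}2^{-j\alpha}\langle f^{p_0}\rangle_{B_j}^{1/p_0}.$$
Monotone convergence extends this to all $f\ge0$. For $p>p_0$, Hölder's inequality and the Hardy–Littlewood maximal theorem now give
$$|u_f(x,t)|\lesssim\mu(B(x,t))^{-1/p}\|f\|_p,\qquad\|N_*u_f\|_p\le C_p\|f\|_p.\tag{6.4}$$

Approximate $f\in L^p$ by functions $\phi_i\in\operatorname{Lip}_c(X)$. The first bound in (6.4) shows that $u_f$ is a locally uniform limit of solutions, hence a solution. The non-tangential upper limit of $|u_f-f(x)|$ at $x$ is at most
$$N_*u_{f-\phi_i}(x)+|f-\phi_i|(x),$$
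which tends to zero in $L^p$. So $u_f\to f$ non-tangentially a.e. Dominated convergence gives convergence in $L^p$.

### Part (c): uniqueness

Let $u$ be a solution with $N_*u\in L^p$ and non-tangential limit $0$ a.e. Put
$$h_\varepsilon(y)=\sup\{|u(x,t)|:\operatorname{dist}(x,y)<t\le\varepsilon\}.$$
By dominated convergence, $\|h_\varepsilon\|_p\to0$ as $\varepsilon\to0$.

We have $h_\varepsilon\ge|u(x,\varepsilon)|$ on $B(x,\varepsilon)$. So (5.1) gives $|u(x,\varepsilon)|\le Cu_{h_\varepsilon}(x,\varepsilon)$ for every $x$. Therefore
$$v=(|u|-Cu_{h_\varepsilon})_+\,1_{\{t>\varepsilon\}}$$
is a continuous subsolution on $Y$, and $v(\cdot,t)\le N_*u$. By Lemma 5.1(3), $v=0$.

Thus $|u|\le Cu_{h_\varepsilon}$ for $t>\varepsilon$. Letting $\varepsilon\to0$ and using (6.4) gives $u=0$. This completes the proof of Theorem 1. ∎
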